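\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\CH}{\mathrm{CH}}

\begin{document}

\title{Anomaly Cancellation and Modularity for Genus One Fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
F-theory predicts that the rational curves in the fibers of an elliptic Calabi-Yau manifold satisfy the Green-Schwarz anomaly cancellation formulas in six and four dimensions. These formulas have been verified under various assumptions on the singular fibers. We prove them for every flat genus one fibration of a smooth projective Calabi-Yau variety over a smooth base, with the curves counted by genus zero Gopakumar-Vafa invariants. The formulas hold in the Chow ring and in every dimension. No section is required, and the singular fibers are arbitrary. We also show that the Green-Schwarz term is exactly the multiple of $E_2(\tau)$ that turns the fiberwise Gromov-Witten four-point function into a Jacobi form.
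\end{abstract}

\maketitle

\section*{Introduction}

Let $\pi:X\to B$ be a flat morphism from a smooth projective Calabi-Yau threefold onto a smooth surface, with general fiber a curve of genus one. Let $f$ be the class of a fiber. For a divisor $D$ on $X$ with $D\cdot f=0$, put $b=-\pi_*(D^2)$. For a curve class $\beta$ with $\pi_*\beta=0$, let $n_\beta$ be the genus zero Gopakumar-Vafa invariant. For instance, an isolated curve with normal bundle $\cO(-1)^{2}$ contributes $1$ to $n_\beta$, and the rulings of a ruled surface over a curve of genus $g$ contribute $2g-2$.

F-theory \cite{MV} attaches to $\pi$ a six dimensional supergravity theory, whose charged particles come from these curves. The theory is consistent only if its anomaly factorizes, so that the Green-Schwarz mechanism \cite{GS,GSW,Sag} can cancel it. In terms of $X$, this is the prediction that
\begin{align}
\sum_\beta n_\beta&=\chi(X)+60\,K_B^2,\label{g0}\\
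\sum_\beta n_\beta\,(D\cdot\beta)^2&=-12\,K_B\cdot b,\label{g2}\\
\sum_\beta n_\beta\,(D\cdot\beta)^4&=6\,b\cdot b.\label{g4}
\end{align}
The sums run over the classes whose degree lies strictly between $0$ and that of $f$. Formula (\ref{g0}) is the geometric form of the relation $n_H-n_V=273-29n_T$ between the numbers of hyper, vector and tensor multiplets.

The geometric study of these conditions goes back to Sadov \cite{Sad}. Grassi and Morrison \cite{GM1,GM2} verified them case by case, under genericity assumptions on the discriminant, and Grassi and Weigand \cite{GW} extended this analysis to certain singular threefolds. Park \cite{Pa} obtained (\ref{g2}) and (\ref{g4}) from physics as identities that should hold on all elliptic Calabi-Yau threefolds. Further physical derivations are given in \cite{GK,CGR}. The use of Gopakumar-Vafa invariants to define the spectrum is developed in \cite{Ka,OS}.

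For fourfolds there are similar formulas involving a flux \cite{CGK}. Bies, Mayrhofer and Weigand \cite{BMW} traced the anomaly conditions for both threefolds and fourfolds to relations between cycles of codimension two. They conjectured that these relations hold in the Chow ring, and checked this in examples. To our knowledge, none of these statements has been proved without hypotheses on the singular fibers.

In ten dimensions, Han, Liu and Zhang \cite{HLZ} derived the Green-Schwarz factorization from the modularity of a characteristic form, in which the Green-Schwarz class appears multiplied by the Eisenstein series $E_2(\tau)$. For elliptic fibrations, Oberdieck and Pixton \cite{OP} conjectured that the Gromov-Witten potentials are quasi-Jacobi forms with a prescribed dependence on $E_2(\tau)$.

In this paper we prove (\ref{g0})--(\ref{g4}) with no hypothesis on the singular fibers. They follow from relations in the Chow ring which hold over a base of any dimension (Theorem \ref{main}). These include the relations conjectured in \cite{BMW}, with the matter cycles defined by Gromov-Witten theory. We then obtain a modularity statement parallel to that of \cite{HLZ} (Theorem \ref{modular}).

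The difficulty is that the fibers over points of codimension two can be complicated and nonreduced. We never classify them. Instead, we realize $X$ as a pullback of a much larger family, in which every reducible or nonreduced fiber other than $I_2$ occurs in codimension at least three. Both sides of each formula are classes of codimension two that commute with pullback, so only $I_2$ matters. Its contribution is read off from the zeros of the Jacobi theta function, which is the determinant of the Dirac operator along the fibers.

Reduction to $(-1,-1)$-curves by deformation is a familiar method for contractible curves \cite{BKL}. For families of nodal curves, our relations are close to the genus one case of Pixton's relations on the Picard stack \cite{BHPSS}, which we do not use.

Section 1 states the formulas, and Section 2 derives them.

\section{Green-Schwarz Type Formulas for Genus One Fibrations}

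Varieties are complex, and Chow groups have rational coefficients. By a \emph{genus one fibration} we mean a flat morphism $\pi:X\to B$ of smooth connected projective varieties, with connected one dimensional fibers, such that $\omega_{X/B}\cong\pi^*\Lambda$ for a line bundle $\Lambda$ on $B$. Put $\lambda=c_1(\Lambda)$ and $T_\pi=T_X-\pi^*T_B$. If $\omega_X$ is trivial, the condition on $\omega_{X/B}$ is automatic and $\lambda=-K_B$.

A nonzero numerical class $\beta\in N_1(X)_\QQ$ is \emph{fibral} if $\pi_*\beta=0$. For such a class, the space $\Mb_{0,n}(X,\beta)$ of stable maps has virtual dimension $\dim B-2+n$. It has a natural map to $B$, again denoted by $\pi$. It is empty if $\beta$ is not the class of a curve. With $\mu$ the M\"obius function, set
\begin{align}
S_\beta&=\sum_{k\ge1}\frac{\mu(k)}{k^2}\,\mathrm{ev}_*[\Mb_{0,1}(X,\beta/k)]^{\vir}\in \CH^2(X),\\
n_\beta&=\sum_{k\ge1}\frac{\mu(k)}{k^3}\,\pi_*[\Mb_{0,0}(X,\beta/k)]^{\vir}\in \CH^2(B).
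\end{align}
The \emph{matter cycle} $S_\beta$ is the virtual cycle swept out by the rational curves of class $\beta$, with multiple covers removed. For a Calabi-Yau threefold, the degree of $n_\beta$ is the Gopakumar-Vafa invariant. The divisor equation gives
\begin{equation}\label{div}
\pi_*(E\cdot S_\beta)=(E\cdot\beta)\,n_\beta
\end{equation}
for every divisor $E$ on $X$.

Fix an ample divisor $A$, and let $\cB$ be the set of fibral classes with $0<A\cdot\beta<A\cdot f$. Only finitely many of them have $S_\beta\neq0$ or $n_\beta\ne0$. We write $\equiv$ for equality in $\CH^2(X)$ modulo $\pi^*\CH^2(B)$.

\begin{theorem}\label{main}
Let $\pi:X\to B$ be a genus one fibration. Let $D$ be a divisor with $D\cdot f=0$, and let $b=-\pi_*(D^2)$. Then
\begin{align}
\sum_{\beta\in\cB}(D\cdot\beta)\,S_\beta&\equiv-12\,\pi^*\lambda\cdot D,\label{m1}\\
\sum_{\beta\in\cB}(D\cdot\beta)^3\,S_\beta&\equiv-6\,\pi^*b\cdot D,\label{m3}\\
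\sum_{\beta\in\cB}n_\beta&=72\lambda^2+\pi_*c_3(T_\pi).\label{m0}
\end{align}
Moreover, for $\beta\in\cB$,
\begin{equation}\label{sym}
n_{f-\beta}=n_\beta,\qquad S_\beta+S_{f-\beta}=\pi^*n_\beta.
\end{equation}
\end{theorem}

Multiplying (\ref{m1}) and (\ref{m3}) by $D$ and using (\ref{div}), we obtain the following.

\begin{corollary}\label{c1}
In $\CH^2(B)$ one has
\begin{equation}\label{even}
\sum_{\beta\in\cB}(D\cdot\beta)^2\,n_\beta=12\,\lambda\, b,\qquad
\sum_{\beta\in\cB}(D\cdot\beta)^4\,n_\beta=6\,b^2.
\end{equation}
\end{corollary}

We next specialize to threefolds. Let $V$ be a real vector bundle of rank six, which plays the role of the tangent bundle of spacetime. Let $L(V)=\prod x_j/\tanh x_j$ be its $L$-class. Let $F=\sum u_iD_i$, where the $D_i$ are divisors of fiber degree zero and the $u_i$ are variables of degree two. Put $b(F)=-\pi_*(F^2)$.

\begin{corollary}\label{c2}
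If $\dim X=3$ and $\omega_X$ is trivial, then (\ref{g0}), (\ref{g2}) and (\ref{g4}) hold. Suppose also that $H^1(\cO_X)=0$, and set
\[
n_T=h^{1,1}(B)-1,\qquad r=h^{1,1}(X)-h^{1,1}(B)-1,\qquad
\mathcal M(F)=h^{2,1}(X)+1-r+\frac12\sum_{\beta\in\cB}n_\beta\,e^{F\cdot\beta}.
\]
Then $\mathcal M(0)=273-29n_T$, and the anomaly polynomial factorizes:
\begin{equation}\label{fact}
\left\{\widehat A(V)\bigl(\mathcal M(F)+n_T+1-\mathrm{ch}\,V_\CC\bigr)-\frac{n_T-1}{8}L(V)\right\}^{(8)}
=\frac1{32}\bigl(2b(F)+p_1(V)K_B\bigr)^2 .
\end{equation}
The square is taken in the intersection form of $B$.
\end{corollary}

\begin{proof}
Riemann-Roch for $\cO_X$ gives $\pi_*c_2(T_\pi)=12\lambda$. Hence $\chi(X)=\int c_3(T_\pi)+12K_B^2$, and (\ref{m0}) becomes (\ref{g0}). Formulas (\ref{g2}) and (\ref{g4}) are (\ref{even}).

If $H^1(\cO_X)=0$, then $q(B)=p_g(B)=0$, so $K_B^2=9-n_T$. Together with $\chi(X)=2(h^{1,1}-h^{2,1})$, this turns (\ref{g0}) into the value of $\mathcal M(0)$. The terms of (\ref{fact}) without $F$ add up to
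\[
\frac{(273-28n_T)(7p_1^2-4p_2)-(275p_1^2-980p_2)+(n_T-1)(16p_1^2-112p_2)}{5760}=\frac{K_B^2\,p_1^2}{32}.
\]
By (\ref{even}), the other terms add up to $\frac18b(F)^2+\frac18p_1\,K_B\cdot b(F)$.
\end{proof}

For fourfolds, pairing (\ref{m1}) and (\ref{m3}) with a flux gives the cancellation of the mixed and cubic anomalies in four dimensions.

\begin{corollary}\label{c3}
Suppose that $\dim X=4$ and $\omega_X$ is trivial. Let $G\in H^4(X,\QQ)$ satisfy $\pi_*G=0$, and put $\chi_\beta=\int_XG\cdot S_\beta$. Then $\chi_{f-\beta}=-\chi_\beta$ for $\beta\in\cB$, and
\[
\frac12\sum_{\beta\in\cB}\chi_\beta\,(D\cdot\beta)=6\int_XG\cdot D\cdot\pi^*K_B,\qquad
\frac12\sum_{\beta\in\cB}\chi_\beta\,(D\cdot\beta)^3=-3\int_XG\cdot D\cdot\pi^*b .
\]
\end{corollary}

We now return to a general genus one fibration. Let $H$ be a divisor with $N=H\cdot f>0$. For $\tau$ in the upper half plane and $z\in \mathrm{NS}(X)_\CC$ with $z\cdot f=0$, consider the four-point function
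\[
\Phi(\tau,z)=\sum_{\beta\ \mathrm{fibral}}(D\cdot\beta)^4\,\pi_*[\Mb_{0,0}(X,\beta)]^{\vir}\,Q^\beta,
\qquad Q^\beta=e^{2\pi i(\tau H/N+z)\cdot\beta}.
\]
Let $\Gamma^1(N)\subset SL_2(\ZZ)$ consist of the matrices congruent to $\left(\begin{smallmatrix}1&0\\ *&1\end{smallmatrix}\right)$ modulo $N$.

\begin{theorem}\label{modular}
The series $\Phi$ converges when $\mathrm{Im}(\tau H/N+z)$ is relatively ample, and
\begin{equation}\label{jac}
\Phi(\tau,z)+\frac{b^2}{4}E_2(\tau)=\frac{1}{2(2\pi i)^2}\sum_{\beta\in\cB}(D\cdot\beta)^4\,n_\beta\;\wp\bigl(\tau,(\tau H/N+z)\cdot\beta\bigr).
\end{equation}
In particular, the left side extends to a meromorphic Jacobi form of weight $2$ and index $0$ over $\Gamma^1(N)$, with values in $\CH^2(B)\otimes\CC$. If $\pi$ has a section, one may take $N=1$.
\end{theorem}

With $G_2=-E_2/24$, this says that $\partial\Phi/\partial G_2=6b^2$. That is the holomorphic anomaly equation of \cite{OP} for these insertions, in genus zero and base degree zero.

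\begin{remark}
A general hypersurface of bidegree $(3,3)$ in $\PP^2\times\PP^2$ is fibered in plane cubics over $\PP^2$ and has no section. It has $\chi=-162$, and $189$ fibers consisting of a line and a conic. Formula (\ref{g0}) reads $189+189=-162+540$.
\end{remark}

\begin{remark}
The smoothness of $X$ and $B$ and the flatness of $\pi$ are used in the proof. We make no claim when they fail. Nor do we group the classes $\beta$ into irreducible representations of the gauge algebra. An anomaly polynomial is determined by its restriction to a Cartan subalgebra, so only the weights are needed.
\end{remark}

\section{Derivation of the Formulas from a Versal Family}

\subsection{Preliminaries}\label{prelim}
We recall some facts about stable maps and genus one curves.

\emph{Base change.} The classes $S_\beta$ and $n_\beta$ are also defined for a flat projective family $\cX\to W$ of curves, with $\cX$ and $W$ smooth and quasi-projective and $\omega_{\cX/W}$ pulled back from $W$. Here $\beta$ is a list of degrees with respect to finitely many relatively ample line bundles. Let $g:B\to W$ be a morphism such that $B$ and $X=\cX\times_WB$ are smooth. Then $\Mb_{0,n}(X,\beta)=\Mb_{0,n}(\cX,\beta)\times_WB$, and
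\begin{equation}\label{bc}
[\Mb_{0,n}(X,\beta)]^{\vir}=g^![\Mb_{0,n}(\cX,\beta)]^{\vir}.
\end{equation}
To see this, replace $W$ by $B\times W$, so that $g$ is an embedding. The sequence
\[
0\to T_X\to T_\cX|_X\to\pi^*N_{B/W}\to0
\]
and the vanishing of $H^1(\cO)$ in genus zero show that the two obstruction theories are compatible. Then \cite[Proposition 5.10]{BF} applies. Thus $S_\beta$ and $n_\beta$ commute with such pullbacks.

\emph{Multiple covers.} If a smooth rational curve in a smooth threefold has normal bundle $\cO(-1)^2$, its $k$-fold covers contribute $k^{-3}$ to the genus zero Gromov-Witten invariant \cite{AM,Vo}.

\emph{The Tate family.} A curve of type $I_2$ consists of two smooth rational curves $R,R'$ meeting transversally at two points. Put $\ell_i=t_1$ for even $i$ and $\ell_i=t_2$ for odd $i$. Glue the threefolds
\begin{equation}\label{tate}
\{x_iy_i=\ell_i\}\subset\CC^2_{x_i,y_i}\times\CC^2_{t_1,t_2},\qquad i\in\ZZ,
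\end{equation}
by $x_{i+1}y_i=1$. Restrict to small $(t_1,t_2)$ and divide by the shift $i\mapsto i+2$. The result is the miniversal deformation of $I_2$.

Its fiber over a point with $t_1t_2\ne0$ is $\CC^*/(t_1t_2)^\ZZ$, with coordinate $x=x_0$. Its fibers over the punctured axes are irreducible and nodal. Both $R$ and $R'$ have normal bundle $\cO(-1)^2$. We label them so that $x/t_1$ is a coordinate on the smooth points of $R$, and $x$ is a coordinate on those of $R'$.

\emph{The function $\wp$.} With $q=e^{2\pi i\tau}$ and $y=e^{2\pi iv}$,
\begin{equation}\label{wp}
\sum_{j\in\ZZ}\frac{q^jy}{(1-q^jy)^2}=\frac{\wp(\tau,v)}{(2\pi i)^2}-\frac{E_2(\tau)}{12}.
\end{equation}

The following lemma lets us treat nonreduced fibers.

\begin{lemma}\label{jacobian}
Let $\pi:Y\to U$ be a flat morphism of smooth varieties with one dimensional fibers. Let $C$ be the fiber over $u$, and let $\xi_1,\dots,\xi_d$ be a basis of $T_u^*U$. Then the section $\pi^*(\xi_1\wedge\dots\wedge\xi_d)$ of $\Omega^d_Y|_C$ is nonzero at the generic point of every component of $C$. The same is therefore true of $\pi^*\xi$, for every $\xi\neq0$.
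\end{lemma}

\begin{proof}
Through a general point of the component, take a smooth hypersurface that meets $C$ in an isolated point. Local coordinates $t_1,\dots,t_d$ on $U$ restrict to a system of parameters on this hypersurface. Their Jacobian determinant is not in the ideal $(t_1,\dots,t_d)$, because its Grothendieck residue is the intersection multiplicity \cite[Chapter 5]{GH}.
\end{proof}

\subsection{The versal family}
Fix $\pi$, $A$ and $D$ as in Theorem \ref{main}. Choose very ample line bundles $A_1,\dots,A_s$ that span $\mathrm{NS}(X)_\QQ$ and satisfy $R^1\pi_*A_i=0$. We arrange that $A_2$ is a multiple of $A$ and that $D=A_1-A_2$. These bundles embed $X$ in a product $P$ of projective spaces, and we use the same letters for the hyperplane bundles of $P$.

Let $W$ be the subset of the Hilbert scheme of $P$ consisting of the curves $C$ with the following properties.
\begin{itemize}
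\item[(a)] $C$ is a local complete intersection, $h^0(\cO_C)=1$, and $\omega_C\cong\cO_C$.
\item[(b)] Each $A_i$ is ample on $C$, and $H^1(C,A_i)=0$.
\item[(c)] $H^1(C,N_C)=0$, where $N_C$ is the normal bundle of $C$ in $P$.
\item[(d)] The total space of the universal curve is smooth along $C$.
\end{itemize}
This subset is open. For (a), note that where $h^0(\cO_C)=h^1(\cO_C)=1$, the direct image of the dualizing sheaf is a line bundle compatible with base change, and it is an open condition that its evaluation map be an isomorphism. By (c), $W$ is smooth, with tangent space $H^0(C,N_C)$. By (b), the Euler sequence and Serre duality,
\begin{equation}\label{euler}
H^1(C,T_P|_C)=0,\qquad H^0(C,\Omega_P|_C)=0.
\end{equation}

\begin{lemma}\label{inW}
Every fiber $C$ of $\pi:X\to B$ is a point of $W$.
\end{lemma}

\begin{proof}
The curve $C$ is a local complete intersection with trivial dualizing sheaf. By Koll\'ar's theorem $R^1\pi_*\omega_X\cong\omega_B$ \cite[Proposition 7.6]{Ko} and base change in top degree, $h^1(\omega_C)=1$. This gives (a). Property (b) holds by the choice of the $A_i$.

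For (c) it suffices, by duality, to show that $H^0(N_C^\vee)=0$. Let $\sigma$ be a section of $N_C^\vee$. Its image in $\Omega_P|_C$ vanishes by (\ref{euler}). Its image in the conormal bundle of $C$ in $X$, which is trivial, is a constant covector $\xi$ on $B$. Hence $\pi^*\xi=0$ in $\Omega_X|_C$, and $\xi=0$ by Lemma \ref{jacobian}. So $\sigma$ is a section of the subbundle $N^\vee_{X/P}|_C$ of $\Omega_P|_C$, and $\sigma=0$.

The Hilbert scheme is thus smooth along the image of $B$. By flatness, $X$ is locally cut out by a regular sequence in the product of $B$ and the universal curve. Since $X$ is smooth, so is this product along $X$. This gives (d).
\end{proof}

We obtain a morphism $g:B\to W$. Replace $W$ by the connected component containing $g(B)$, and put $d=\dim W$. Let $\pi:\cX\to W$ be the universal curve. Then $\cX$ is smooth and $X=\cX\times_WB$. The classes $D$, $A$, $\lambda$, $b$ and $T_\pi$ are all pulled back from classes on $\cX$ or $W$, which we denote by the same letters. On $\cX$, a fibral class means a list of degrees with respect to the $A_i$. On $X$, such a list determines the numerical class.

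\begin{lemma}\label{van}
Let $C$ be the fiber of $\cX$ over $w\in W$, and let $C'\subset C$ be a closed subscheme.
\begin{enumerate}
\item If $C'\ne C$, then $H^1(\cO_{C'})=0$.
\item If some component of $C$ is not contained in the support of $C'$, then $H^1(T_\cX|_{C'})=0$.
\item If $C$ is irreducible and nonreduced, and $C'=C_{\mathrm{red}}$, then $h^1(T_\cX|_{C'})\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I\subset\cO_C$ be the ideal of $C'$. For a vector bundle $E$ on $C$, Serre duality on $C$ gives
\begin{equation}\label{dual}
H^1(E|_{C'})^*=\{\sigma\in H^0(C,E^\vee):I\sigma=0\}.
\end{equation}
Since $H^0(\cO_C)=\CC$, this proves (1).

We claim that every section of $\Omega_\cX|_C$ has the form $\pi^*\xi$ with $\xi\in T_w^*W$. Consider the conormal sequence of $\cX\subset P\times W$, restricted to $C$:
\[
0\to N_C^\vee\to\Omega_P|_C\oplus(T_w^*W\otimes\cO_C)\to\Omega_\cX|_C\to0 .
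\]
Since $T_wW=H^0(N_C)$, the map $H^1(N_C^\vee)\to T_w^*W\otimes H^1(\cO_C)$ is, up to sign, the Serre duality isomorphism. So the sequence is exact on global sections, and the claim follows from (\ref{euler}).

In case (2), a section $\pi^*\xi$ killed by $I$ vanishes at the generic point of a component of $C$. Hence $\xi=0$ by Lemma \ref{jacobian}.

In case (3), let $\mathfrak m\neq0$ be the maximal ideal of the Artinian local ring at the generic point of $C$. The annihilator of $\mathfrak m$ is contained in $\mathfrak m$, so its square is zero. If $I$ killed $\pi^*\xi_1$ and $\pi^*\xi_2$ for independent $\xi_1,\xi_2$, then $\pi^*(\xi_1\wedge\xi_2)$ would vanish at the generic point. This contradicts Lemma \ref{jacobian}.
\end{proof}

\subsection{The fibers in codimension two}
If a fiber $C$ is reduced, then $T_wW=H^0(N_C)$ maps onto $H^0(T^1_C)$, the space of first order deformations of its singularities. Indeed, the kernel of $N_C\to T^1_C$ is a quotient of $T_P|_C$, and so has no $H^1$. Thus \emph{$W$ is versal for the singularities of every reduced fiber}.

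Let $W^\circ\subset W$ be the set of points whose fiber is integral or of type $I_2$. It is open. Let $Z\subset W^\circ$ be the $I_2$ locus. By versality, $Z$ is smooth of codimension two, and near $Z$ the family is the pullback of the Tate family by a submersion.

\begin{proposition}\label{codim}
The complement of $W^\circ$ has codimension at least three in $W$.
\end{proposition}

\begin{proof}
The locus of nonintegral fibers is a proper closed subset of $W$. Let $Z_0$ be an irreducible component of it of codimension $c\le2$, and let $C$ be the fiber over a general point $w\in Z_0$. We must show that $c=2$ and that $C$ is of type $I_2$.

\emph{Step 1: a transversal slice.} By Lemma \ref{van}(1), each reduced component $R$ of $C$ has arithmetic genus zero, so $R\cong\PP^1$. Since $w$ is general, $R$ extends to a smooth family over an \'etale neighborhood of $w$ in $Z_0$. We may also assume that the intersections of these families are flat over $Z_0$. In particular, the image of $d\pi$ contains $T_wZ_0$ at every point of $C$.

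Let $U\subset W$ be a smooth subvariety of dimension $c$ transversal to $Z_0$ at $w$. Then $Y=\pi^{-1}(U)$ is smooth along $C$, and
\[
N_{R/\cX}=N_{R/Y}\oplus\cO^{d-c}.
\]
The bundle $N_{R/Y}$ has rank $c$ and degree $-2$, and $h^1(N_{R/Y})=h^1(T_\cX|_R)$.

We will use the following observation twice. Suppose that $C_{\mathrm{red}}$ is a local complete intersection, with conormal bundle $E$ in $Y$. Filter $\cO_C$ by the powers of its nilradical. The graded pieces are quotients of the bundles $\mathrm{Sym}^jE$. Since $H^1(\cO_C)\neq0$,
\begin{equation}\label{obs}
H^1(C_{\mathrm{red}},\mathrm{Sym}^jE)\ne0\quad\text{for some }j\ge0.
\end{equation}

\emph{Step 2: $C$ is reducible.} Otherwise $C$ is nonreduced, and $h^1(N_{R/Y})\le1$ by Lemma \ref{van}(3). Then $N_{R/Y}$ is $\cO(-2)$, $\cO(-1)^2$ or $\cO\oplus\cO(-2)$. In each case its dual is a sum of line bundles of nonnegative degree, which contradicts (\ref{obs}).

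Lemma \ref{van}(2) now gives $h^1(N_{R/Y})=0$. Hence $c=2$, and $N_{R/Y}=\cO(-1)^2$ for every component $R$.

\emph{Step 3: no two components meet in a scheme of length one.} Suppose that $R_1$ and $R_2$ do. Then $C'=R_1\cup R_2$ is a nodal curve of genus zero.

If $C$ has a third component, then $H^1(T_\cX|_{C'})=0$ by Lemma \ref{van}(2). So near $C'$, the space of stable maps to $\cX$ is smooth of dimension $d-2$ and is smooth over the stack of prestable curves. The maps with singular domain therefore form a locus of dimension $d-3$. But $C'$ moves as a nodal curve over $Z_0$, which has dimension $d-2$. This is a contradiction.

If $C$ has no third component, then $C'=C_{\mathrm{red}}$. The restriction of $E$ to $R_i$ has colength one in $N^\vee_{R_i/Y}=\cO(1)^2$, so it is $\cO\oplus\cO(1)$. Thus $\mathrm{Sym}^jE$ has only summands of nonnegative degree on both components, and its $H^1$ vanishes. This contradicts (\ref{obs}).

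\emph{Step 4.} As $C$ is connected, some two components meet, and they do so in length at least two. Their union then has $H^1(\cO)\ne0$, so it equals $C$ by Lemma \ref{van}(1). Since $\chi(\cO_C)=0$, the length is exactly two. Hence $C$ is of type $I_2$ or has a tacnode. By versality, tacnodes occur in codimension three.
\end{proof}

Put $\cX^\circ=\pi^{-1}(W^\circ)$. By the proposition and flatness, restriction gives isomorphisms
\begin{equation}\label{restr}
\CH^2(W)\cong\CH^2(W^\circ),\qquad\CH^2(\cX)\cong\CH^2(\cX^\circ).
\end{equation}
In the next three subsections we work over $W^\circ$.

\subsection{The matter cycles}
Let $\widetilde Z\to Z$ be the \'etale double cover which parametrizes the components of the $I_2$ fibers. Let $\widetilde Z_\beta$ be the part on which the component has class $\beta$, and let $\cR_\beta\to\widetilde Z_\beta$ be the family of these components. Both are empty unless $0<A\cdot\beta<A\cdot f$. We write $[\widetilde Z_\beta]$ and $[\cR_\beta]$ for the pushforwards of their fundamental classes to $W^\circ$ and $\cX^\circ$.

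\begin{proposition}\label{matter}
Over $W^\circ$, the following hold.
\begin{enumerate}
\item If $0<A\cdot\beta<A\cdot f$, then $S_\beta=[\cR_\beta]$ and $n_\beta=[\widetilde Z_\beta]$.
\item If $\beta\notin\QQ f$, then $n_\beta=\sum_{j\ge0}[\widetilde Z_{\beta-jf}]$.
\end{enumerate}
\end{proposition}

\begin{proof}
In both cases, every stable map of class $\beta/k$ lies over $Z$. The virtual classes push forward to cycles of top dimension on $\pi^{-1}(Z)$ and on $Z$. By (\ref{bc}), their coefficients can be computed on a two dimensional slice transversal to $Z$, that is, in the Tate family.

In case (1), a stable map has too small a degree to cover a whole fiber. It is therefore a $k$-fold cover of a single component $R$, for some $k$. These covers contribute $k^{-3}$ with no marked point, and $k^{-2}[R]$ with one marked point. M\"obius inversion gives (1).

For (2), let $N_{a,a'}$ be the genus zero invariant of the Tate family in the class $aR+a'R'$, where $a\ne a'$. It suffices to show that $N_{a,a'}=k^{-3}$ if $(a,a')$ is $k(j+1,j)$ or $k(j,j+1)$ with $j\geq0$, and that $N_{a,a'}=0$ otherwise.

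A genus zero map lifts to the covering space (\ref{tate}), uniquely up to the shift, and its image lies in a finite chain of rational curves. Keep finitely many charts which cover this chain, and deform their equations to $x_iy_i=\ell_i+\epsilon_i$. A compact curve in the deformed threefold lies over a point $(t_1,t_2)$ where at least two of the $\ell_i+\epsilon_i$ vanish. If all the indices involved have the same parity, its class has $a=a'$. So a curve with $a\ne a'$ lies over an intersection point of two transversal lines. The moduli spaces in these classes are therefore proper over the space of parameters $\epsilon$, and their invariants do not depend on $\epsilon$.

For distinct $\epsilon_i$, there is exactly one compact curve for each pair $i<i'$ of opposite parity, and there are no others. These curves are disjoint and have normal bundle $\cO(-1)^2$. Their classes are the connected subchains of odd length. Up to the shift, exactly one such subchain has class $(j+1,j)$, and exactly one has class $(j,j+1)$. The multiple cover formula finishes the proof.
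\end{proof}

The two components of an $I_2$ fiber have complementary classes. So part (1) gives (\ref{sym}) over $W^\circ$, as well as
\begin{equation}\label{twoZ}
\sum_{0<A\cdot\beta<A\cdot f}n_\beta=2[Z].
\end{equation}

\subsection{The theta divisor}
Let $L$ be any line bundle on $\cX^\circ$ of degree zero on the fibers. In this subsection $D=c_1(L)$ and $b=-\pi_*(D^2)$, and $\equiv$ means equality modulo $\pi^*\CH^2(W^\circ)$.

\begin{proposition}\label{theta}
One has
\begin{equation}\label{star}
\pi^*\Bigl(\frac b2-\lambda\Bigr)\cdot D\equiv-\frac1{12}\sum_\beta\bigl((D\cdot\beta)^3-(D\cdot\beta)\bigr)[\cR_\beta].
\end{equation}
\end{proposition}

\begin{proof}
Suppose first that $L$ is trivial on the generic fiber. All fibers in codimension one are integral, so $L$ is a pullback from $W^\circ$. Both sides of (\ref{star}) are then $\equiv0$. From now on we assume that $L$ is nontrivial on the generic fiber.

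The complex $R\pi_*L$ has rank zero. The canonical section of $(\det R\pi_*L)^{-1}$ vanishes exactly where $L$ has a nonzero section on the fiber. Let $\Theta$ be its divisor. Since $R\pi_*\cO=\cO-\Lambda^{-1}$ in $K$-theory, Riemann-Roch gives
\begin{equation}
[\Theta]=-\tfrac12\pi_*(D^2)-c_1(R\pi_*\cO)=\tfrac b2-\lambda .
\end{equation}

\emph{Step 1: localization to $Z$.} Let $\widetilde\Theta$ be the normalization of a component of $\Theta$, and pull the family back to it. The generic fiber is integral, and $L$ is trivial on it. So $L$ has a rational section whose divisor lies over divisors of $\widetilde\Theta$.

Over a prime divisor which does not map into $Z$, the general fiber is integral. The contribution of this divisor is then a pullback. Over a prime divisor which maps into $Z$, the contribution is of the form $aR+a'R'$ on the general fiber. It is congruent to $a-a'$ times the family of the curves $R$.

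Fix a component $Z_1$ of $Z$, and let $(k,-k)$ be the degrees of $L$ on $(R,R')$, with $k\geq0$. If $k=0$, then $L$ is trivial on all fibers over $\Theta$ near $Z_1$. It is then locally a pullback from $\widetilde\Theta$, so $a=a'$. If $k>0$, the sign of the degree distinguishes $R$ from $R'$ along all of $Z_1$. Let $\cR_1$ be the family of the curves $R$ over $Z_1$. We have shown that
\[
\pi^*\Theta\cdot D\equiv\sum_{Z_1}c(Z_1)\,[\cR_1],
\]
where the sum is over the components with $k>0$. The coefficient $c(Z_1)$ is computed on a two dimensional slice $U$ transversal to $Z_1$ at a general point. It is the sum of the numbers $a-a'$ over the branches of $\Theta\cap U$, counted with multiplicity.

\emph{Step 2: the branches.} Over $U$ we have the Tate family. Locally, $L$ is given by a sum, with signs, of sections through smooth points of the central fiber. Along a section through $R$, the coordinate $x$ is $t_1$ times a unit. Along a section through $R'$, it is a unit. So the class of $L$ in $\CC^*/(t_1t_2)^\ZZ$ is $v\,t_1^k$, where $v$ is a holomorphic unit on $U$.

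The theta divisor of an elliptic curve is the origin with multiplicity one. Away from the axes, $\Theta$ is therefore the sum of the divisors $v\,t_1^k=(t_1t_2)^j$ for $j\in\ZZ$. Only those with $0<j<k$ meet a small neighborhood of the origin.

On the nodal fibers over $t_2=0$, the class of $L$ in $\CC^*$ is $v\,t_1^k\neq1$. On those over $t_1=0$, it is a unit times $t_2^{-k}$, which is also not $1$. Hence $\Theta$ contains neither axis, and
\begin{equation}
\Theta\cap U=\sum_{j=1}^{k-1}\ \bigl\{v\,t_1^{k-j}=t_2^{\,j}\bigr\}.
\end{equation}

\emph{Step 3: the coefficients.} Take a branch of the $j$-th curve, with uniformizer $s$. Let $\alpha$ and $\alpha'$ be the orders of $t_1$ and $t_2$ on it, so that $(k-j)\alpha=j\alpha'$. The surface over this branch has singularities $xy=s^{\alpha}$ and $xy=s^{\alpha'}$ at the two nodes. On it,
\[
R\cdot R'=-R\cdot R=\frac1\alpha+\frac1{\alpha'}=\frac{k}{j\alpha'} .
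\]
Since $aR+a'R'$ has degree $k$ on $R$, we get $a-a'=-j\alpha'$. The sum of the $\alpha'$ over the branches of the $j$-th curve is its intersection number with $t_2=0$, which is $k-j$. Therefore
\[
c(Z_1)=-\sum_{j=1}^{k-1}j(k-j)=-\frac{k^3-k}{6}.
\]

Finally, let $\cR_1'$ be the family of the curves $R'$ over $Z_1$. Then $[\cR_1']\equiv-[\cR_1]$. So $Z_1$ contributes $(k^3-k)([\cR_1]-[\cR_1'])\equiv2(k^3-k)[\cR_1]$ to the sum in (\ref{star}), as required.
\end{proof}

\subsection{The gravitational term}

\begin{proposition}\label{grav}
Over $W^\circ$ one has $\pi_*c_3(T_\pi)=2[Z]-72\lambda^2$.
\end{proposition}

\begin{proof}
The integral fibers are smooth, nodal or cuspidal Weierstrass cubics. Their classical invariants $g_2$, $g_3$ and $\Delta$ are sections of $\Lambda^4$, $\Lambda^6$ and $\Lambda^{12}$ over $W^\circ\setminus Z$. They are defined using a local section of $\pi$, and do not depend on its choice. They extend across $Z$, which has codimension two. In the Tate family, $g_2$ is a unit and $\Delta$ is a unit times $t_1t_2$.

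By versality, the divisor of $\Delta$ is reduced, and $g_2$ and $g_3$ cut out the locus $Z'$ of cuspidal fibers transversally. Thus $[\Delta]=12\lambda$ and $[Z']=24\lambda^2$.

Let $i:\Xi\to\cX^\circ$ be the critical scheme of $\pi$. In the versal families of the node and the cusp, $\Xi$ is smooth of codimension two and $\Omega_{\cX/W}\cong I_\Xi\otimes\omega_{\cX/W}$. Put $e=c_1(N_{\Xi/\cX})$. Then
\[
\mathrm{ch}\,\Omega_{\cX/W}=\exp(\lambda)\bigl(1-[\Xi]+\tfrac12i_*e+\cdots\bigr),
\]
which gives $c_3(T_\pi)=\lambda[\Xi]-i_*e$.

The map $\Xi\to\Delta$ is the normalization. Its conductor $\mathfrak c$ has multiplicity one on each of the two sheets over $Z$, and multiplicity two over $Z'$. Computing $K_\Xi$ from $\Delta\subset W^\circ$ and from $\Xi\subset\cX^\circ$, we find
\[
K_W+12\lambda-\mathfrak c=K_\Xi=K_W+\lambda+e .
\]
Hence
\[
\pi_*i_*e=11\lambda\cdot12\lambda-2[Z]-2[Z']=84\lambda^2-2[Z].
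\]
Since $\pi_*[\Xi]=12\lambda$, the proposition follows.
\end{proof}

\subsection{Derivation of the Green-Schwarz formulas and of modularity}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{theta} to $D$ and to $2D$. Doubling $D$ multiplies $b$ by four, so the linear and the cubic terms in (\ref{star}) agree separately. By Proposition \ref{matter}(1), this gives (\ref{m1}) and (\ref{m3}) over $W^\circ$. Formula (\ref{m0}) over $W^\circ$ follows from (\ref{twoZ}) and Proposition \ref{grav}, and (\ref{sym}) was noted above.

By (\ref{restr}), all these relations hold over $W$. Now pull them back by $g:B\to W$. The classes $S_\beta$ and $n_\beta$ commute with this pullback by (\ref{bc}). So do $\lambda$, $b$ and $\pi_*c_3(T_\pi)$, by flatness. A list of degrees which is not that of a fibral class on $X$ contributes zero, because the corresponding spaces of stable maps to $X$ are empty.
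\end{proof}

\begin{proof}[Proof of Theorem \ref{modular}]
Only classes with $D\cdot\beta\ne0$ contribute to $\Phi$, and these are not in $\QQ f$. By Proposition \ref{matter}, (\ref{restr}) and (\ref{bc}), we have $n_{\beta+jf}=n_\beta$ for such $\beta\in\cB$ and all $j\geq0$. All other classes outside $\QQ f$ have $n_\beta=0$. Since $Q^f=q$, summing over multiple covers gives
\[
\Phi=\sum_{\beta\in\cB}(D\cdot\beta)^4\,n_\beta\sum_{j\ge0}\frac{q^jQ^\beta}{(1-q^jQ^\beta)^2}.
\]
The series converges in the stated region. Indeed, if $n_\beta\ne0$ then $\beta$ is effective, so $|Q^\beta|<1$.

The function $y/(1-y)^2$ is invariant under $y\mapsto1/y$. Pairing $\beta$ with $f-\beta$ by (\ref{sym}) and using (\ref{wp}), we obtain
\[
\Phi=\frac12\sum_{\beta\in\cB}(D\cdot\beta)^4\,n_\beta\left(\frac{\wp\bigl(\tau,(\tau H/N+z)\cdot\beta\bigr)}{(2\pi i)^2}-\frac{E_2(\tau)}{12}\right).
\]
By Corollary \ref{c1}, the coefficient of $E_2(\tau)$ is $-b^2/4$. This proves (\ref{jac}).

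Each term on the right of (\ref{jac}) is a multiple of $\wp(\tau,z\cdot\beta+m\tau/N)$ with $m\in\ZZ$. This function has weight $2$ under $\Gamma^1(N)$. It is also invariant under $z\mapsto z+E+\tau E'$, for integral divisors $E,E'$ of fiber degree zero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} P. S. Aspinwall and D. R. Morrison, Topological field theory and rational curves, \emph{Comm. Math. Phys.} 151 (1993).

\bibitem{BHPSS} Y. Bae, D. Holmes, R. Pandharipande, J. Schmitt and R. Schwarz, Pixton's formula and Abel-Jacobi theory on the Picard stack, \emph{Acta Math.} 230 (2023).

\bibitem{BF} K. Behrend and B. Fantechi, The intrinsic normal cone, \emph{Invent. Math.} 128 (1997).

\bibitem{BMW} M. Bies, C. Mayrhofer and T. Weigand, Algebraic cycles and local anomalies in F-theory, \emph{JHEP} (2017).

\bibitem{BKL} J. Bryan, S. Katz and N. C. Leung, Multiple covers and the integrality conjecture for rational curves in Calabi-Yau threefolds, \emph{J. Algebraic Geom.} 10 (2001).

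\bibitem{CGR} P. Corvilain, T. W. Grimm and D. Regalado, Chiral anomalies on a circle and their cancellation in F-theory, \emph{JHEP} (2018).

\bibitem{CGK} M. Cveti\v c, T. W. Grimm and D. Klevers, Anomaly cancellation and abelian gauge symmetries in F-theory, \emph{JHEP} (2013).

\bibitem{GM1} A. Grassi and D. R. Morrison, Group representations and the Euler characteristic of elliptically fibered Calabi-Yau threefolds, \emph{J. Algebraic Geom.} 12 (2003).

\bibitem{GM2} A. Grassi and D. R. Morrison, Anomalies and the Euler characteristic of elliptic Calabi-Yau threefolds, \emph{Commun. Number Theory Phys.} 6 (2012).

\bibitem{GW} A. Grassi and T. Weigand, On topological invariants of algebraic threefolds with ($\QQ$-factorial) singularities, arXiv preprint, 2018.

\bibitem{GS} M. B. Green and J. H. Schwarz, Anomaly cancellations in supersymmetric $D=10$ gauge theory and superstring theory, \emph{Phys. Lett. B} 149 (1984).

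\bibitem{GSW} M. B. Green, J. H. Schwarz and P. C. West, Anomaly-free chiral theories in six dimensions, \emph{Nucl. Phys. B} 254 (1985).

\bibitem{GH} P. Griffiths and J. Harris, \emph{Principles of Algebraic Geometry}, Wiley, 1978.

\bibitem{GK} T. W. Grimm and A. Kapfer, Anomaly cancelation in field theory and F-theory on a circle, \emph{JHEP} (2016).

\bibitem{HLZ} F. Han, K. Liu and W. Zhang, Anomaly cancellation and modularity, arXiv preprint, May 2012.

\bibitem{Ka} A.-K. Kashani-Poor, Determining F-theory matter via Gromov-Witten invariants, \emph{Comm. Math. Phys.} 386 (2021).

\bibitem{Ko} J. Koll\'ar, Higher direct images of dualizing sheaves I, \emph{Ann. of Math.} 123 (1986).

\bibitem{MV} D. R. Morrison and C. Vafa, Compactifications of F-theory on Calabi-Yau threefolds I, II, \emph{Nucl. Phys. B} 473 and 476 (1996).

\bibitem{OP} G. Oberdieck and A. Pixton, Gromov-Witten theory of elliptic fibrations: Jacobi forms and holomorphic anomaly equations, \emph{Geom. Topol.} 23 (2019).

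\bibitem{OS} P.-K. Oehlmann and T. Schimannek, GV-spectroscopy for F-theory on genus-one fibrations, \emph{JHEP} (2020).

\bibitem{Pa} D. S. Park, Anomaly equations and intersection theory, \emph{JHEP} (2012).

\bibitem{Sad} V. Sadov, Generalized Green-Schwarz mechanism in F theory, \emph{Phys. Lett. B} 388 (1996).

\bibitem{Sag} A. Sagnotti, A note on the Green-Schwarz mechanism in open-string theories, \emph{Phys. Lett. B} 294 (1992).

\bibitem{Vo} C. Voisin, A mathematical proof of a formula of Aspinwall and Morrison, \emph{Compositio Math.} 104 (1996).

\end{thebibliography}

\end{document}
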